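\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\rr}{\mathsf r}
\newcommand{\eps}{\varepsilon}
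\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\title[Spectral isolation of normal metrics]{Spectral isolation of normal homogeneous metrics with small isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Riemannian metric is spectrally isolated if every nearby metric with the same Laplace spectrum is isometric to it. We prove that the standard metric on a compact homogeneous space $K/L$ is spectrally isolated among all Riemannian metrics, provided that $K$ is semisimple with no direct factor $\Sp(n)$, and that $\fl^\perp$ meets transversally an adjoint orbit from each wall of the Weyl chamber. The latter condition follows from a strict form of the Benoist--Kobayashi inequality. The theorem applies to the full flag manifolds of all simple groups of rank at least two, and to infinite families of partial flag manifolds, Stiefel manifolds and Ledger--Obata spaces.

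On the same spaces, we show that a symmetric tensor of any order with zero integrals over closed geodesics is potential. Our main tools are a positivity property of second-order perturbation theory and Kostant's theorem on covariants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
Two metrics on a closed manifold are \emph{isospectral} if their Laplacians on functions have the same eigenvalues with the same multiplicities. A metric $g_0$ is \emph{spectrally isolated} if it has a neighbourhood, in the $C^\infty$ topology on the space of all metrics, in which every metric isospectral to $g_0$ is isometric to $g_0$. This property is delicate: there are non-trivial isospectral deformations arbitrarily close to round spheres \cite{Gordon,Schueth}. Isolation is known for flat metrics \cite{Kuwabara}, round spheres \cite{Tanno} and hyperbolic metrics \cite{Sharafutdinov}. Gordon, Schueth and Sutton \cite{GSS} pointed out that they knew of no example outside of constant curvature.

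Normal homogeneous metrics are natural candidates, since their eigenvalues have very large multiplicities. The results available for them usually restrict the competing metric. Bi-invariant metrics are isolated among left-invariant ones \cite{GSS}, and naturally reductive metrics on a simple group are isolated within their own class \cite{GS}. The recent characterization of complex projective space in \cite{LiuXu} concerns K\"ahler competitors. We study the \emph{isolation problem} for normal metrics with no such restriction.

Behind this problem lies a linear one. Guillemin \cite{Guillemin} showed that an infinitesimal isospectral deformation of a compact symmetric space integrates to zero over maximal flat tori. The kernels of this transform and of the geodesic ray transform have been determined on projective spaces and Grassmannians \cite{Michel,GG,EG}; see also \cite{KTV,Ilmavirta} for functions. These works depend on the totally geodesic submanifolds and the parallel curvature of a symmetric space. For a general quotient $K/L$ we use instead the position of $\fl^\perp$ relative to the adjoint orbits, that is, the moment map of the cotangent bundle.

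\subsection{Description of results}
Let $K$ be a compact connected semisimple Lie group, $L\subseteq K$ a closed subgroup, and $g_0$ the standard metric on $K/L$. More generally, $g_0$ may be any rational normal metric (see \ref{ss:normal}). Assume that $K$ has no direct factor isomorphic to $\Sp(n)$, $n\geq1$. We call $(K,L)$ \emph{wall-transverse} if each wall of the Weyl chamber contains a point whose adjoint orbit meets $\fl^\perp$ transversally at some point (Definition \ref{def:wt}).

For $y\in\fl$, write $\rho_\fk(y)$ and $\rho_\fl(y)$ for the sums of the positive eigenvalues of $i\ad y$ on $\fk_\C$ and $\fl_\C$, and $\|\ad y\|$ for its largest eigenvalue on $\fk_\C$. Consider the inequality
\begin{equation}\label{eq:BK}
2\rho_\fl(y)+\|\ad y\|<\rho_\fk(y)\qquad\text{for all non-zero }y\in\fl .
\end{equation}
This strengthens the inequality $2\rho_\fl\leq\rho_\fk$, by which Benoist and Kobayashi \cite{BK} characterize temperedness of the complexified space. We prove the following implications (Proposition \ref{prop:criterion}, Theorem \ref{thm:main} and Theorem \ref{thm:ray}):
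\[
\eqref{eq:BK}\ \Longrightarrow\ (K,L)\text{ is wall-transverse}\ \Longrightarrow\
\begin{cases}
g_0\text{ is spectrally isolated among all metrics},\\
\text{every zero-energy symmetric tensor is potential}.
\end{cases}
\]
This solves the isolation problem for the standard metrics on the following spaces, among others (Corollary \ref{cor:examples}):
\begin{itemize}
\item all full flag manifolds of simple groups of rank at least two, and all Aloff--Wallach spaces;
\item the flag manifolds $\SU(n)/\mathrm S(\mathrm U(n_1)\times\cdots\times\mathrm U(n_q))$ with every $n_i<n/2$;
\item the Stiefel manifolds $\SO(n)/\SO(m)$ with $n\geq2m\geq4$;
\item the Ledger--Obata spaces $F^m/\mathrm{diag}(F)$ with $m\geq4$;
\item the positively curved Berger space $\SO(5)/\SO(3)$.
\end{itemize}
We know of no earlier published isolation theorem, among all metrics, for a metric that is not locally symmetric. Spaces with large isotropy groups lie outside our theorem (see Remark \ref{rem:limits}).

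The proof starts from a sequence of isospectral metrics converging to $g_0$. As in Sharafutdinov's work \cite{Sharafutdinov}, heat invariants give a non-zero solenoidal limit direction $h$. The second-order variation of an eigenvalue is a sum of terms of both signs. For suitable eigenfunctions attached to a closed geodesic, however, all the dominant terms have the same sign. This forces $h$ to have zero integral over that geodesic. A division theorem for polynomial maps on $\fl^\perp$ then shows that $h$ is potential, which is a contradiction.

\subsection{Organization}
Section \ref{sec:prelim} fixes notation and translates tensors into polynomial maps. Section \ref{sec:geometry} proves the division theorem and applies it to the ray transform. Section \ref{sec:eigen} contains the positivity argument, and Section \ref{sec:isolation} deduces spectral isolation. In Section \ref{sec:pairs} we prove the numerical criterion and work out the examples.

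\section{Preliminaries}\label{sec:prelim}

\subsection{Normal metrics}\label{ss:normal}
Let $K$ and $L$ be as above, and put $M=K/L$. Fix an invariant inner product $\langle\cdot,\cdot\rangle$ on $\fk$ and extend it bilinearly to $\fg=\fk_\C$. Its restriction to $\fp=\fl^\perp$ defines a \emph{normal metric} $g_0$ on $M$. This metric is \emph{standard} if the inner product is minus the Killing form. Let $G$ be the complexification of $K$, let $H\subseteq G$ be that of the identity component of $L$, and let $\fh=\fl_\C$. Centralizers are written $\fl_x$, $\fk_x$, $\fg_x$. Hermitian products are written $(\cdot,\cdot)$, and Haar measures have total mass one.

Given a maximal torus $T\subseteq K$, we identify its character group with a lattice $\Lambda\subseteq\ft$, so that $\lambda\in\Lambda$ is the character $\exp X\mapsto e^{i\langle\lambda,X\rangle}$. We call $g_0$ \emph{rational} if $\langle\Lambda,\Lambda\rangle\subseteq\Z$ after rescaling the inner product. The standard metric is rational, and so is every normal metric when $K$ is simple. Our statements do not depend on the scale, so we assume throughout that
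\[
\langle\Lambda,\Lambda\rangle\subseteq\Z .
\]
Let $2\rho$ be the sum of the positive roots. The Casimir operator acts on the irreducible module $V_\lambda$ of highest weight $\lambda$ by the integer $c_\lambda=\langle\lambda,\lambda+2\rho\rangle$. The Laplacian $\Delta$ of $g_0$ is the Casimir operator acting on right $L$-invariant functions on $K$.

The geodesics of $M$ are the curves $t\mapsto k\exp(tx)L$ with $k\in K$ and $x\in\fp$. We call $x\in\fk$ \emph{rational} if it is conjugate to an element of $\mathbb Q\Lambda$. The geodesics associated with a rational $x\in\fp$ are closed.

\begin{definition}\label{def:wt}
An element $x\in\fp$ is \emph{admissible} if it is regular in $\fk$, rational, and satisfies $\fl_x=0$. The \emph{wall} of a simple root $\alpha$ is the set of $\xi\in\ft$ with $\langle\alpha,\xi\rangle=0$ and $\langle\beta,\xi\rangle>0$ for all other simple roots $\beta$. The pair $(K,L)$ is \emph{wall-transverse} if, for every simple root $\alpha$, some $x\in\fp$ with $\fl_x=0$ is conjugate to a point of the wall of $\alpha$.
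\end{definition}

The condition $\fl_x=0$ is equivalent to $\fp+[\fk,x]=\fk$, which explains the name. Our assumption that $K$ has no direct factor $\Sp(n)$ will be used in the equivalent form
\begin{equation}\label{eq:noSp}
\text{no root lies in }2\Lambda .
\end{equation}
If $K=\Sp(n)$ and $-1\in L$, one may replace $K$ by $K/\{\pm1\}$, which satisfies \eqref{eq:noSp}.

\subsection{Symmetric tensors}\label{ss:tensors}
Let $\rr$ be the right regular representation of $K$, and let $L^2(K)=\bigoplus_\tau E_\tau$ be its decomposition into finite-dimensional isotypic components. Write $k\cdot x$ for the initial velocity of $k\exp(tx)L$. A smooth complex symmetric $m$-tensor $h$ on $M$ determines the map
\[
f:\fp\to C^\infty(K),\qquad f(x)(k)=h(k\cdot x,\dots,k\cdot x).
\]
This identifies symmetric $m$-tensors with homogeneous polynomial maps of degree $m$ satisfying $f(\Ad_lx)=\rr(l)f(x)$ for $l\in L$. The components $f_\tau:\fp\to E_\tau$ correspond to tensors $h_\tau$, and $h=\sum_\tau h_\tau$ is an orthogonal decomposition in $L^2$.

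Let $D$ be the symmetrized covariant derivative and $\delta$ its formal adjoint. A tensor is \emph{potential} if it lies in the image of $D$, and \emph{solenoidal} if it lies in the kernel of $\delta$. Differentiation along geodesics shows that $D$ corresponds to the operation sending $u$ to $x\mapsto\rr(x)u(x)$.

We say that $h$ has \emph{zero energy} if $h(\dot\gamma,\dots,\dot\gamma)$ integrates to zero over every closed geodesic $\gamma$. For rational $x\in\fp$, averaging over the circle $\exp(\mathbb Rx)$ is the orthogonal projection onto $\ker\rr(x)$. A zero-energy tensor therefore satisfies
\begin{equation}\label{eq:ze}
f_\tau(x)\in\rr(x)E_\tau\qquad\text{for all $\tau$ and all admissible }x\in\fp .
\end{equation}

\section{The geometry of $\fl^\perp$}\label{sec:geometry}

Throughout this section, $(K,L)$ is wall-transverse.

\subsection{Dimension estimates}
Let $\cB$ be the variety of Borel subalgebras of $\fg$. For a simple root $\alpha$, let $\cP_\alpha$ be the variety of minimal parabolic subalgebras of type $\alpha$, and let $\pi_\alpha:\cB\to\cP_\alpha$ be the associated $\mathbb P^1$-bundle.

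\begin{lemma}\label{lem:generic}
We have $\fh\cap\fq=0$ for all $\fq$ in a dense open subset of $\cP_\alpha$.
\end{lemma}

\begin{proof}
The condition is open, so one example suffices. Take $x$ as in Definition \ref{def:wt} and a maximal torus whose Lie algebra contains $x$. Then $\fq=\fg_x\oplus\bigoplus_{\langle\beta,x\rangle>0}\fg_\beta$ belongs to $\cP_\alpha$. Let $y\in\fh\cap\fq$ have root components $y_\beta$. Its conjugate $\bar y$ with respect to $\fk$ also lies in $\fh$, so that
\[
0=\langle x,[y,\bar y]\rangle=\langle[x,y],\bar y\rangle=i\sum_\beta\langle\beta,x\rangle\,\|y_\beta\|^2 .
\]
Hence $y\in\fh\cap\fg_x=0$.
\end{proof}

The next proof uses the device by which Vinberg \cite{Vinberg} established the monotonicity of complexity.

\begin{lemma}\label{lem:codim}
If $d\geq1$, then $\{\fb\in\cB:\dim(\fh\cap\fb)\geq d\}$ has codimension at least $d+1$.
\end{lemma}

\begin{proof}
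For an irreducible $H$-variety $Y$, let $c(Y)$ be the codimension of a general orbit. Suppose that $Y\subsetneq\cB$ is closed, irreducible and $H$-stable. Any two points of $\cB$ are joined by a chain of fibres of the maps $\pi_\alpha$, so there is an $\alpha$ for which $Y'=\pi_\alpha^{-1}(\pi_\alpha(Y))$ is larger than $Y$. The map $Y\to\pi_\alpha(Y)$ is then generically finite, which gives $c(Y)=c(\pi_\alpha(Y))\leq c(Y')$.

Repeat this until $Y'=\cB$. At the last step the image under $\pi_\alpha$ is all of $\cP_\alpha$, and Lemma \ref{lem:generic} yields
\[
c(Y)\leq c(\cP_\alpha)=\dim\cB-1-\dim\fh .
\]
Now let $Y$ be a component of the set in the statement. It is proper by Lemma \ref{lem:generic}, and $c(Y)\geq\dim Y-\dim\fh+d$. The two inequalities prove the claim.
\end{proof}

For a linear subspace $\fs\subseteq\ft_\C$, let $Z(\fs)$ be the set of $x\in\fp_\C$ whose semisimple part is conjugate to an element of $\fs$. The bound in (iii) below is an instance of Knop's equidimensionality theorem for invariant moment maps \cite{Knop}.

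\begin{proposition}\label{prop:dims}
The following statements hold.
\begin{itemize}
\item[(i)] The elements of $\fp_\C$ that are not regular in $\fg$ have codimension at least three.
\item[(ii)] The regular semisimple $x\in\fp_\C$ with $\fh\cap\fg_x\neq0$ have codimension at least two.
\item[(iii)] We have $\codim Z(\fs)\geq\codim\fs$. If $\fs$ is a hyperplane, then $Z(\fs)$ is an irreducible hypersurface.
\end{itemize}
\end{proposition}

\begin{proof}
We begin with (iii). For $\fb\in\cB$ with nilradical $\fn$, let $\fs_\fb\subseteq\fb$ be the preimage of $\fs$ under $\fb\to\fb/\fn\cong\ft_\C$. Then $Z(\fs)$ is the image of $\{(\fb,x):x\in\fp_\C\cap\fs_\fb\}$. The fibre of this set over $\fb$ is $(\fh+\fs_\fb^\perp)^\perp$, which has dimension
\begin{equation}\label{eq:fibre}
\dim\fp-\dim\cB-\codim\fs+\dim(\fh\cap\fs_\fb^\perp).
\end{equation}
Note that $\fs_\fb^\perp\subseteq\fb$. Over the open set where $\fh\cap\fb=0$, we obtain a vector bundle of total dimension $\dim\fp-\codim\fs$. By Lemma \ref{lem:codim}, the remaining part has strictly smaller dimension. Hence $Z(\fs)$ has the stated codimension bound, and at most one component attains it. If $\fs$ is a hyperplane, then $Z(\fs)$ is the zero set of a homogeneous polynomial of positive degree. All of its components then have codimension one, and (iii) follows.

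For (ii), take $\fs=\ft_\C$, so that $\fs_\fb^\perp=\fn$. If $x\in\fb$ is as in (ii) and $d=\dim(\fh\cap\fn)$, then $\dim(\fh\cap\fb)\geq d+1$. Such $\fb$ have codimension at least $d+2$, and (ii) follows from \eqref{eq:fibre}.

For (i), we first note that a non-regular $x\in\fg$ lies in $[\fq,\fq]^\perp$ for some $\alpha$ and $\fq\in\cP_\alpha$. Indeed, let $x=s+n$ be its Jordan decomposition. Choose positive roots so that $\fg_s$ is a standard Levi subalgebra and $n$ is a sum of positive root vectors. Since $n$ is not regular in $\fg_s$, its component along some simple root $\alpha$ of $\fg_s$ vanishes, and the standard $\fq\in\cP_\alpha$ has the required property.

The space $\fp_\C\cap[\fq,\fq]^\perp$ has dimension $\dim\fp-\dim\cP_\alpha-3+\dim(\fh\cap[\fq,\fq])$. It therefore suffices to show that $\{\fq:\dim(\fh\cap\fq)\geq d\}$ has codimension at least $d$ in $\cP_\alpha$. For $d=1$ this is Lemma \ref{lem:generic}. For $d\geq2$, every Borel subalgebra $\fb$ of such a $\fq$ satisfies $\dim(\fh\cap\fb)\geq d-1$, and Lemma \ref{lem:codim} applies.
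\end{proof}

\subsection{Admissible elements}

\begin{lemma}\label{lem:dense}
The admissible elements are Zariski dense in $\fp_\C$. If $\chi\in\Lambda$ is not a multiple of a root, then the admissible elements of $Z(\chi^\perp)$ are Zariski dense in $Z(\chi^\perp)$.
\end{lemma}

\begin{proof}
Let $\fp^\circ$ be the open set of regular $x\in\fp$ with $\fl_x=0$. By Proposition \ref{prop:dims}(i) and (ii), it is non-empty and connected. Let $\xi:\fp^\circ\to\ft$ send $x$ to its dominant conjugate. Up to conjugation, the differential of $\xi$ at $x$ is the orthogonal projection $\fp\to\fk_x$, which is onto because $\fl\cap\fk_x=0$. Thus $\xi$ is a submersion. Admissible elements are therefore dense in $\fp^\circ$, and also in the preimage of every rational hyperplane. This proves the first assertion.

Let $\Omega\subseteq\ft$ consist of the points conjugate to some $x\in\fp$ with $\fl_x=0$. This set is open by transversality, and it is stable under $-1$ and under the Weyl group $W$. Its regular part is the union of the connected sets $w\,\xi(\fp^\circ)$, $w\in W$. By wall-transversality, $\Omega$ contains a small ball centred on the wall of each simple root $\alpha$, and this ball meets both $\xi(\fp^\circ)$ and $s_\alpha\xi(\fp^\circ)$. It follows that $\Omega$ is connected.

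Since $\Omega=-\Omega$, the function $\langle\chi,\cdot\rangle$ vanishes somewhere on $\Omega$. The non-empty relatively open set $\Omega\cap\chi^\perp$ contains regular points, as $\chi$ is not a multiple of a root. Hence $\xi^{-1}(w\chi^\perp)$ is a non-empty real hypersurface of $\fp^\circ$ for some $w\in W$. It lies in the irreducible hypersurface $Z(\chi^\perp)$, and so is Zariski dense there.
\end{proof}

\subsection{The division theorem}
We will use the following result of Kostant \cite{Kostant}. If $E$ is a finite-dimensional $G$-module and $e=\dim E^T$, then there are equivariant polynomial maps $F_1,\dots,F_e:\fg\to E$ whose values are linearly independent at every regular element. Combining this with codimension estimates is a technique of Dixmier \cite{Dixmier} and Panyushev \cite{Panyushev}.

\begin{theorem}\label{thm:division}
Assume \eqref{eq:noSp}. Let $E$ be a finite-dimensional complex $K$-module, and let $f:\fp_\C\to E$ be a polynomial map with $f(x)\in xE$ for all admissible $x$. Then $f(x)=x\,u(x)$ for some polynomial map $u:\fp_\C\to E$.
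\end{theorem}

\begin{proof}
Let $\mathcal A$ be the set of hyperplanes $\chi^\perp\subseteq\ft_\C$, where $\chi$ is a root or a non-zero weight of $E$. Off the corresponding hypersurfaces $Z(\chi^\perp)$, the kernel of $x$ on $E$ has dimension $e$. Put $\cO=\C[\fp_\C]$ and consider the sequence
\[
0\longrightarrow\cO^{e}\xrightarrow{\ (F_i)\ }\cO\otimes E\xrightarrow{\ x\ }\cO\otimes E\longrightarrow\mathcal C\longrightarrow0 ,
\]
in which $\mathcal C$ is the cokernel. Equivariance gives $xF_i(x)=0$, so this is a complex. An element of the kernel of $x$ is a combination of the $F_i$ with rational coefficients. These coefficients have no poles at regular elements of $\fg$, so they are polynomials by Proposition \ref{prop:dims}(i). The sequence is therefore exact.

Thus $\mathcal C$ has projective dimension at most two. At regular elements the first map is locally split, and the projective dimension is at most one. By the Auslander--Buchsbaum formula, the height of an associated prime of $\mathcal C$ equals the projective dimension there. This height is at most two, so the prime lies in the regular locus by Proposition \ref{prop:dims}(i), and its height is then at most one. Consequently it suffices to prove that $f$ vanishes in $\mathcal C$ at the generic point of each irreducible hypersurface $Z\subseteq\fp_\C$. By faithful flatness, it is enough to solve $f=xu$ holomorphically near one point $z\in Z$.

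Choose $z\in Z$ general. By Proposition \ref{prop:dims}, it is regular, and its semisimple part is conjugate to some $s\in\ft_\C$ lying on at most one hyperplane of $\mathcal A$.

Suppose first that $s$ lies on no such hyperplane, or on $\alpha^\perp$ for a root $\alpha$. We claim that the kernel of $z$ on $E$ has dimension $e$. This is clear in the first case. In the second, a weight $q\alpha$ has $2q\in\Z$, and hence $q\in\Z$ by \eqref{eq:noSp}. The kernel $\bigoplus_{q\in\Z}E_{q\alpha}$ of $s$ is thus a sum of $e$ odd-dimensional irreducible modules for the copy of $\mathfrak{sl}_2$ attached to $\alpha$. The nilpotent part of $z$ is a non-zero element of this $\mathfrak{sl}_2$, and the claim follows.

Near $z$, the spaces $xE$ therefore form a vector bundle. It is the common kernel of Kostant's covariants $F_1^*(x),\dots,F_e^*(x)$ for $E^*$. The polynomials $F_i^*(x)(f(x))$ vanish at admissible elements, and so identically by Lemma \ref{lem:dense}. Hence $f$ is a section of this bundle, and $f=xu$ is solvable near $z$.

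Suppose now that $s\in\chi^\perp$, where $\chi$ is not a multiple of a root. Then $Z=Z(\chi^\perp)$ and $z$ is regular semisimple. We may assume that $\fh\cap\fg_z=0$, by Proposition \ref{prop:dims}(ii). Near $z$, write $x=\Ad_{g(x)}\xi(x)$ with $g(x)\in G$ and $\xi(x)\in\ft_\C$ holomorphic and $\xi(z)=s$. As in Lemma \ref{lem:dense}, $\xi$ is a submersion, so $\langle\chi,\xi\rangle$ is a reduced local equation of $Z$.

Decompose $g(x)^{-1}f(x)=\sum_\mu f_\mu(x)$ into weight components. The previous case gives $f_0=0$. On the open subset of $Z$ where $x$ has maximal rank, the condition $f(x)\in xE$ is Zariski closed, so it holds throughout by Lemma \ref{lem:dense}. Hence $f_\mu$ vanishes on $Z$ whenever $\mu$ is a multiple of $\chi$. The map
\[
u(x)=g(x)\sum_{\mu\neq0}\frac{f_\mu(x)}{i\langle\mu,\xi(x)\rangle}
\]
is therefore holomorphic near $z$, and it satisfies $xu=f$.
\end{proof}

\subsection{The ray transform}

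\begin{theorem}\label{thm:ray}
Let $(K,L)$ be wall-transverse and assume \eqref{eq:noSp}. A smooth solenoidal symmetric tensor on $M$ that satisfies \eqref{eq:ze} is zero. Consequently, every zero-energy symmetric tensor of order $m\geq1$ is potential, and every zero-energy function vanishes.
\end{theorem}

\begin{proof}
Let $h$ be solenoidal of order $m$ and satisfy \eqref{eq:ze}. Theorem \ref{thm:division} gives $f_\tau(x)=\rr(x)u_\tau(x)$. We may take $u_\tau$ homogeneous of degree $m-1$, and zero if $m=0$. Averaging over $L$ makes it equivariant. Each $h_\tau$ is thus potential, hence orthogonal to $h$, and so $h=0$. The second assertion follows from the decomposition of a smooth symmetric tensor into a solenoidal and a potential part, since potential tensors have zero energy.
\end{proof}

\section{The eigenfunctions attached to a closed geodesic}\label{sec:eigen}

\subsection{A sequence of invariant vectors}\label{ss:sequence}
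Fix an admissible $x\in\fp$. Take $T$ to be its centralizer, and choose the positive roots so that $x$ is dominant. The group $S=L\cap T$ is finite. Let $\Lambda_S\subseteq\Lambda$ be the lattice of characters trivial on $S$. After replacing $x$ by a positive multiple, we have $x\in\Lambda_S$.

Choose $\nu\in\Lambda_S\cap x^\perp$ so that $\langle\nu,\nu+2\rho\rangle$ is as small as possible, and put $\lambda_j=jx+\nu$. These weights are dominant for $j\geq j_0$, say. For $\chi\in\Lambda$, define the integer
\[
d_j(\chi)=c_{\lambda_j+\chi}-c_{\lambda_j}=2j\langle x,\chi\rangle+\langle\chi,\chi+2\nu+2\rho\rangle .
\]
If $\chi\perp x$, then $d_j(\chi)=d(\chi)$ does not depend on $j$. The choice of $\nu$ ensures that
\begin{equation}\label{eq:positive}
d(\chi)\geq0\qquad\text{for all }\chi\in\Lambda_S\cap x^\perp .
\end{equation}

Let $U_d$ be the degree filtration of the enveloping algebra of $\fg$. The symbol $\sigma_u$ of $u\in U_d$ is the homogeneous polynomial of degree $d$ on $\fk$ determined by multiplicativity and by $\sigma_X(y)=i\langle X,y\rangle$ for $X\in\fg$. Let $e_\lambda\in V_\lambda$ be a unit highest weight vector. Averages of such vectors are familiar from the theory of quantization and reduction \cite{GuSt}. We prove what we need directly.

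\begin{lemma}\label{lem:laplace}
The vector $\int_Lle_{\lambda_j}\,dl$ is non-zero for large $j$. If $v_j$ is its normalization and $u\in U_d$, then
\[
\lim_{j\to\infty}j^{-d}(uv_j,v_j)=\int_L\sigma_u(\Ad_lx)\,dl .
\]
\end{lemma}

\begin{proof}
Averaging $u$ over $L$ changes neither side, so assume that $u$ is $L$-invariant. Put $\Phi_\lambda(k)=(ke_\lambda,e_\lambda)$. If $w_j$ is the unnormalized vector, then $(uw_j,w_j)=\int_L\rr(u)\Phi_{\lambda_j}\,dl$. Since $\Phi_{\lambda+\mu}=\Phi_\lambda\Phi_\mu$, the Leibniz rule gives
\[
\rr(u)\Phi_{\lambda_j}=\Phi_x^{\,j-j_0-d}\sum_{s=0}^dj^s\Psi_s .
\]
The functions $\Psi_s$ are smooth and independent of $j$, and $\Psi_d(1)=\sigma_u(x)$. They are left $S$-invariant, as is $\Phi_x$.

We have $|\Phi_x|\leq1$, with equality only on $T$. For $Y\in\fl$, the relation $\langle x,Y\rangle=0$ gives
\[
\Phi_x(\exp Y)=1-\tfrac12\|Ye_x\|^2+O(|Y|^3).
\]
This quadratic form is non-degenerate on $\fl$, because $\fl\cap\ft=0$. Laplace's method at the points of $S$ now yields
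\[
\lim_{j\to\infty}j^{\frac12\dim L-d}(uw_j,w_j)=C\sigma_u(x),
\]
where $C>0$ does not depend on $u$. Comparison with the case $u=1$ completes the proof.
\end{proof}

\subsection{Tensor products}
Let $E$ be a finite-dimensional unitary $K$-module. The highest weights in $E\otimes V_{\lambda_j}$ have the form $\lambda_j+\chi$, with $\chi$ a weight of $E$. Let $\Pi_{j,\chi}$ be the projection onto the corresponding isotypic component, and write $v_\chi$ for the weight components of $v\in E$.

\begin{lemma}\label{lem:weights}
Let $F\in E\otimes U_2$, and assume that its symbol $\phi:\fk\to E$ is $L$-equivariant on $\fp$. Then $j^{-4}\|\Pi_{j,\chi}Fv_j\|^2$ converges to $\|\phi(x)_\chi\|^2$.
\end{lemma}

\begin{proof}
Let $I_1,\dots,I_\ell$ be basic invariant polynomials on $\fk$, of degrees $m_1,\dots,m_\ell$. Choose central elements $z_a\in U_{m_a}$ with symbols $I_a$. Let $Y_a$ be the action of $z_a$ on $E\otimes V_{\lambda_j}$ minus its action on the second factor. By the coproduct formula, $Y_a$ comes from a fixed element of $\operatorname{End}(E)\otimes U_{m_a-1}$, whose symbol at $y$ is the action of $-i\nabla I_a(y)$ on $E$. At $y=x$, this symbol is the scalar $\langle\nabla I_a(x),\mu\rangle$ on each weight space $E_\mu$.

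On the other hand, $z_a$ acts on $V_\lambda$ by a polynomial in $\lambda$ with leading term $I_a(\lambda)$. Thus $j^{1-m_a}Y_a$ acts on the image of $\Pi_{j,\mu}$ by a scalar that converges to the same number $\langle\nabla I_a(x),\mu\rangle$.

Since $x$ is regular, the vectors $\nabla I_a(x)$ form a basis of $\ft$. We can therefore choose a polynomial $q$ that takes the value $1$ at $(\langle\nabla I_a(x),\chi\rangle)_a$ and the value $0$ at the tuples of all other weights of $E$. The operators
\[
Q_j=q(j^{1-m_1}Y_1,\dots,j^{1-m_\ell}Y_\ell)
\]
then satisfy $\|Q_j-\Pi_{j,\chi}\|\to0$. As $\|Fv_j\|=O(j^2)$, it remains to find the limit of $j^{-4}(Q_jFv_j,Fv_j)$. Apply Lemma \ref{lem:laplace} to each monomial of $q$. The resulting integrand is constant on $\Ad_Lx$ by equivariance, and its value at $x$ is $\|\phi(x)_\chi\|^2$.
\end{proof}

\subsection{The positivity argument}
For an eigenvalue $c$ of $\Delta$, let $\cE_c$ be the eigenspace and $P_c$ the orthogonal projection onto it. Let $R_c=\sum_{c'\neq c}(c'-c)^{-1}P_{c'}$ be the reduced resolvent. The group $K$ acts on $\cE_c$ by left translation.

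\begin{proposition}\label{prop:positivity}
Let $h$ be a smooth symmetric $2$-tensor, and let $A$ be a differential operator on $M$ with leading part $\sum h_{ab}\nabla_a\nabla_b$. Assume that there is a constant $C$ such that, for every eigenvalue $c$ and every $\varphi\in\cE_c$,
\begin{equation}\label{eq:two}
P_cA\varphi=0\qquad\text{and}\qquad\Big|\int_K(R_cAk\varphi,Ak\varphi)\,dk\Big|\leq C(1+c)\|\varphi\|^2 .
\end{equation}
Then $h$ satisfies \eqref{eq:ze}.
\end{proposition}

\begin{proof}
Fix an admissible $x$ and use the notation of \ref{ss:sequence}. On right $L$-invariant functions we may write $A=\sum_Ia_I\,\rr(X_I)$. Here $a_I\in C^\infty(K)$, and the $X_I$ are the monomials of degree at most two in a basis of $\fp$. Put $F=\sum_Ia_I\otimes X_I$. Its component $F_\tau\in E_\tau\otimes U_2$ has symbol $-f_\tau$ on $\fp$.

For $w\in V_{\lambda_j}$, define
\[
m_w:L^2(K)\otimes V_{\lambda_j}\to L^2(K),\qquad m_w(a\otimes v)(k)=a(k)(kv,w).
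\]
This map intertwines the tensor product representation with $\rr$. If $w$ is a unit vector, Schur orthogonality gives
\[
\int_K\|m_{kw}\Theta\|^2\,dk=\frac{\|\Theta\|^2}{\dim V_{\lambda_j}}\qquad\text{for all }\Theta .
\]
The function $\varphi_w=m_w(1\otimes v_j)$ is an eigenfunction on $M$ with eigenvalue $c_{\lambda_j}$. It satisfies $k\varphi_w=\varphi_{kw}$ and $A\varphi_w=m_w(Fv_j)$. Setting
\[
b_j(\tau,\chi)=j^{-4}\|\Pi_{j,\chi}F_\tau v_j\|^2 ,
\]
we obtain, for every eigenvalue $c'$,
\[
\int_K\|P_{c'}Ak\varphi_w\|^2\,dk=j^4\|\varphi_w\|^2\sum_{c_{\lambda_j+\chi}=c'}\ \sum_\tau b_j(\tau,\chi).
\]
Since $c_{\lambda_j}=O(j^2)$, the two conditions \eqref{eq:two} give
\begin{equation}\label{eq:flux}
b_j(\tau,\chi)=0\ \text{ if }d_j(\chi)=0,\qquad\text{and}\qquad
\sum_\tau\sum_{d_j(\chi)\neq0}\frac{b_j(\tau,\chi)}{d_j(\chi)}=O(j^{-2}).
\end{equation}

The denominators are non-zero integers. Moreover, $\sum_\chi b_j(\tau,\chi)\leq C'\sum_I\|a_{I,\tau}\|^2$ with $C'$ independent of $j$ and $\tau$, and the right side is summable in $\tau$. We may therefore pass to the limit term by term. Lemma \ref{lem:weights} gives $b_j(\tau,\chi)\to\|f_\tau(x)_\chi\|^2$, while $|d_j(\chi)|\to\infty$ unless $\chi\perp x$. Hence
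\[
\sum_\tau\sum_{\chi\perp x,\ d(\chi)\neq0}\frac{\|f_\tau(x)_\chi\|^2}{d(\chi)}=0 .
\]
The vector $f_\tau(x)$ is fixed by $S$, so only $\chi\in\Lambda_S$ contribute. By \eqref{eq:positive}, every term is non-negative and must vanish. The first part of \eqref{eq:flux} deals with $d(\chi)=0$. Thus $f_\tau(x)_\chi=0$ for all $\chi\perp x$, which says that $f_\tau(x)\in\rr(x)E_\tau$.
\end{proof}

\section{The isolation theorem}\label{sec:isolation}

In this section, $g_j$ is a sequence of metrics on $M$ that are isospectral to $g_0$ and converge to $g_0$ in the $C^\infty$ topology. All norms and covariant derivatives are those of $g_0$, unless they occur in an invariant of another metric.

\subsection{The solenoidal gauge}\label{ss:gauge}
After pulling back $g_j$ by diffeomorphisms, we may assume that $h_j=g_j-g_0$ is solenoidal for large $j$ and still tends to zero in $C^\infty$. This is a form of Ebin's slice theorem \cite{Ebin}, and we recall the argument.

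For a vector field $X$, let $\psi_X(p)=\exp_pX(p)$. Consider $(X,g)\mapsto\delta(\psi_X^*g)$, with $X$ of class $C^{s+2,1/2}$ and orthogonal to the Killing fields, and with $g$ of class $C^{s+4}$. This is a $C^1$ map into the $1$-forms of class $C^{s,1/2}$ orthogonal to the Killing fields. Its derivative in $X$ at $(0,g_0)$ is the elliptic isomorphism $2\delta D$. The implicit function theorem gives solutions $X_j\to0$ of $\delta(\psi_{X_j}^*g_j)=0$. They are smooth by elliptic regularity. Local uniqueness shows that they converge to zero for every $s$.

Put $\eps_j=\|h_j\|_{L^2}$. The $h_j$ are bounded in every Sobolev space, so interpolation gives
\begin{equation}\label{eq:interp}
\|h_j\|_{C^N}=O(\eps_j^{5/6})\qquad\text{for every }N .
\end{equation}
Let $\bar h_j$ be the average of $h_j$ over $K$. It lies in the finite-dimensional space of invariant tensors.

\subsection{Perturbation of eigenvalues}
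For $g=g_0+h$, conjugate the Laplacian of $g$ by the square root of its volume density. The result is a self-adjoint operator $\Delta_h$ on $L^2(M,g_0)$ with the same spectrum, and its coefficients are smooth functions of the $2$-jet of $h$. In the norm of operators $H^2\to L^2$, we have
\[
\Delta_h=\Delta+A(h)+B(h)+O(\|h\|_{C^2}^3).
\]
Here $A(h)$ and $B(h)$ are symmetric differential operators of order at most two, respectively linear and quadratic in $h$, and they depend $K$-equivariantly on $h$. The leading part of $A(h)$ is $\sum h_{ab}\nabla_a\nabla_b$.

\begin{lemma}\label{lem:schur}
For each eigenvalue $c$ of $\Delta$,
\begin{equation}\label{eq:schur}
P_cA(h_j)P_c=P_c\big(A(h_j)R_cA(h_j)-B(h_j)\big)P_c+O(\|h_j\|_{C^2}^3).
\end{equation}
Moreover, $\|\bar h_j\|=O(\|h_j\|_{C^2}^2)$.
\end{lemma}

\begin{proof}
Put $N_j=\Delta_{h_j}-\Delta$ and $Q=1-P_c$. For large $j$, the operator $Q(\Delta_{h_j}-c)Q:QH^2\to QL^2$ has an inverse $R_{c,j}=R_c+O(\|h_j\|_{C^2})$. Eliminating the $Q$-component identifies $\ker(\Delta_{h_j}-c)$ with the kernel on $\cE_c$ of
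\[
P_cN_jP_c-P_cN_jR_{c,j}QN_jP_c .
\]
By isospectrality, this kernel has dimension $\dim\cE_c$. The displayed operator is therefore zero, which proves \eqref{eq:schur}.

Averaging over $K$ gives $P_cA(\bar h_j)P_c=O(\|h_j\|_{C^2}^2)$. If $h$ is invariant, then $A(h)$ commutes with $K$ and hence with $\Delta$. The vanishing of all the $P_cA(h)P_c$ then forces $A(h)=0$, and so $h=0$. As the invariant tensors form a finite-dimensional space, finitely many $c$ suffice for this conclusion. The bound on $\bar h_j$ follows.
\end{proof}

\subsection{Heat invariants}
The heat invariants $a_m(g)$ depend only on the spectrum. For $m\geq3$, it is known \cite{Gilkey,BGO} that
\begin{equation}\label{eq:heat}
a_m(g)=\kappa_m\int_M\Big((m^2-m-1)\,|\nabla^{m-2}\scal|^2+2\,|\nabla^{m-2}\Ric|^2+J_m\Big)\,d\mathrm{vol}_g .
\end{equation}
Here $\kappa_m\neq0$, and $J_m$ is a linear combination of complete contractions of at least three factors $\nabla^p\mathrm{Rm}$, of total weight $\sum(p+2)=2m$. The use of these invariants to obtain compactness follows Sharafutdinov \cite{Sharafutdinov}.

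\begin{lemma}\label{lem:compact}
We have $\|h_j\|_{H^m}=O(\eps_j)$ for every $m$.
\end{lemma}

\begin{proof}
We may assume that $m>3+\frac12\dim M$. Expand the identity $a_m(g_0+h_j)=a_m(g_0)$ to second order in $h_j$. The remainder is $O(\|h_j\|_{C^N}^3)$ for some $N$, and hence $O(\eps_j^{5/2})$ by \eqref{eq:interp}.

The linear term is a $K$-invariant functional of $h_j$, so it depends only on $\bar h_j$. By Lemma \ref{lem:schur} and the Sobolev embedding, it is $O(\|h_j\|_{H^{m-1}}^2)$.

The quadratic term is a sum of integrals of contractions of $\nabla^ph_j$ and $\nabla^qh_j$ with curvature factors of $g_0$, of total weight $2m$. If at least one such curvature factor is present, then $p+q\leq2m-2$, and integration by parts bounds the integral by $O(\|h_j\|_{H^{m-1}}^2)$. This covers all contributions of $J_m$. It also covers those of the first two terms in \eqref{eq:heat}, except when both factors are linearized. Writing $\scal'$ and $\Ric'$ for the linearizations at $g_0$, we conclude that
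\[
(m^2-m-1)\|\nabla^{m-2}\scal'(h_j)\|_{L^2}^2+2\|\nabla^{m-2}\Ric'(h_j)\|_{L^2}^2=O\big(\|h_j\|_{H^{m-1}}^2+\eps_j^{5/2}\big).
\]

For solenoidal $h$, we have $2\Ric'(h)=\nabla^*\nabla h-\nabla d\tr h$ up to terms of order zero \cite[1.174]{Besse}. The symbol $h\mapsto|\zeta|^2h+(\tr h)\,\zeta\otimes\zeta$ of this operator is injective for $\zeta\neq0$, as one sees by taking the trace. The elliptic estimate now gives
\[
\|h_j\|_{H^m}^2=O\big(\|h_j\|_{H^{m-1}}^2+\eps_j^{5/2}\big).
\]
Finally, $\|h_j\|_{H^{m-1}}\leq\eta\|h_j\|_{H^m}+C_\eta\eps_j$ for every $\eta>0$, and a small $\eta$ proves the lemma.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm:main}
Let $K$ be a compact connected semisimple Lie group with no direct factor $\Sp(n)$, and let $L\subseteq K$ be a closed subgroup such that $(K,L)$ is wall-transverse. Then every rational normal metric on $K/L$, and in particular the standard metric, is spectrally isolated among all Riemannian metrics.
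\end{theorem}

\begin{proof}
Otherwise there is a sequence $g_j$ as above in which no term is isometric to $g_0$. We place it in the gauge of \ref{ss:gauge}, so that $\eps_j>0$. By Lemma \ref{lem:compact}, a subsequence of $h_j/\eps_j$ converges in $C^\infty$ to a solenoidal tensor $h$ with $\|h\|_{L^2}=1$. By Lemmas \ref{lem:schur} and \ref{lem:compact}, we may also assume that $\bar h_j/\eps_j^2$ converges to an invariant tensor $h'$.

Put $A=A(h)$. Dividing \eqref{eq:schur} by $\eps_j$ and passing to the limit gives $P_cAP_c=0$ for every $c$. If we instead average \eqref{eq:schur} over $K$ and divide by $\eps_j^2$, the limit is
\[
\int_K(R_cAk\varphi,Ak\varphi)\,dk=(A(h')\varphi,\varphi)+\int_K(B(h)k\varphi,k\varphi)\,dk,\qquad\varphi\in\cE_c .
\]
The operators $A(h')$ and $B(h)$ have order at most two and do not depend on $c$. The right side is therefore bounded by $C(1+c)\|\varphi\|^2$, with $C$ independent of $c$. Proposition \ref{prop:positivity} shows that $h$ satisfies \eqref{eq:ze}. Theorem \ref{thm:ray} then gives $h=0$, a contradiction.
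\end{proof}

\section{The wall-transverse pairs}\label{sec:pairs}

\subsection{A numerical criterion}
The weight count in the following proof is of the kind introduced by Belkale and Kumar \cite{BelkaleKumar}.

\begin{proposition}\label{prop:criterion}
If $(K,L)$ satisfies \eqref{eq:BK}, then it is wall-transverse.
\end{proposition}

\begin{proof}
Fix a simple root $\alpha$. The weight $\lambda=2\rho-\alpha$ lies on the wall of $\alpha$, so $\cP_\alpha$ is the orbit of the highest weight line in $\mathbb P(V_\lambda)$. It suffices to find a non-zero vector above $\cP_\alpha$ with a closed $H$-orbit and a finite stabilizer. Indeed, a vector $v$ of minimal norm in that orbit satisfies $(Yv,v)=0$ for all $Y\in\fl$ (cf.\ \cite{KempfNess}). It is a multiple of $ke_\lambda$ for some $k\in K$, and so $x=\Ad_k\lambda$ lies in $\fp$. Any $Y\in\fl_x$ acts on $v$ by the scalar $i\langle x,Y\rangle=0$, whence $\fl_x=0$.

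Suppose that there is no such vector. By the Hilbert--Mumford criterion \cite{GIT}, each $v$ above $\cP_\alpha$ admits a non-trivial one-parameter subgroup $\gamma$ of $H$ for which $\lim_{t\to0}\gamma(t)v$ exists. There are countably many $\gamma$ up to conjugacy. Fix one, corresponding to $y\in\fl$, and grade $\fg$ and $\fh$ by its weights. Let $P\subseteq G$ be the parabolic subgroup with Lie algebra $\fg_{\geq0}$. The points of $\cP_\alpha$ for which the limit exists form a finite union of $P$-orbits. Hence, for some $\gamma$, one of these orbits $P\cdot\fq$ has dense $H$-saturation.

We may take $\fq$ to contain the Lie algebra of a maximal torus through $\gamma$. Let $n_+$ and $n_-$ be the sums of the absolute values of the positive and negative weights of $\gamma$ on $\fg/\fq$. The weight of $\gamma$ on the line above $\fq$ is $n_--n_+$, and it is non-negative because the limit exists. The roots occurring in $\fg/\fq$ form a system of negative roots with one root removed. Therefore
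\[
\rho_\fk(y)-\|\ad y\|\leq n_++n_-\leq2n_- .
\]

Density and generic smoothness give $\Ad_p\fh+\fg_{\geq0}+\fq=\fg$ for some $p\in P$. For each integer $b\geq1$, the map $\Ad_p$ preserves $\fg_{>-b}$ and so induces a surjection
\[
\fh/\fh_{>-b}\longrightarrow\fg/(\fg_{>-b}+\fq).
\]
Summing dimensions over $b$ gives $n_-\leq\rho_\fl(y)$. This contradicts \eqref{eq:BK}.
\end{proof}

Condition \eqref{eq:BK} depends only on the Lie algebras, and it passes from $L$ to any closed subgroup of $L$.

\subsection{Examples}

\begin{corollary}\label{cor:examples}
On each of the following spaces, the standard metric is spectrally isolated among all Riemannian metrics, and the conclusions of Theorem \ref{thm:ray} hold.
\begin{itemize}
\item[(i)] $K/L$, where $K\not\cong\Sp(n)$ is simple with dual Coxeter number $\mathsf h^\vee$, and $\dim L-\rank L\leq\mathsf h^\vee-3$.
\item[(ii)] $\SU(n)/L$, where $L\subseteq\mathrm S(\mathrm U(n_1)\times\cdots\times\mathrm U(n_q))$, $\sum n_i=n$, and every $n_i<n/2$.
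\item[(iii)] $\SO(n)/L$, where $L\subseteq\SO(m)$ and $n\geq2m\geq4$.
\item[(iv)] $F^m/\mathrm{diag}(F)$, where $F$ is simple and either $m\geq4$, or $m=3$ and $\rank F\geq2$.
\item[(v)] $K/L$, where $K$ is simple and adjoint, not of type $A_1$ or $A_2$, and $L$ is a principal three-dimensional subgroup.
\end{itemize}
\end{corollary}

When $\rank K\geq2$, case (i) allows every $L$ whose identity component is a torus. It thus includes the Aloff--Wallach spaces and, on taking $K$ adjoint, the full flag manifolds. Case (v) includes the Berger space.

\begin{proof}
We verify \eqref{eq:BK} in each case. Condition \eqref{eq:noSp} is clear, except that in (iv) one should first divide by the diagonal copy of the centre of $F$.

(i) Let $y$ be dominant and let $\theta$ be the highest root, so that $\|\ad y\|=\langle\theta,y\rangle$. The other positive roots not orthogonal to $\theta$ form $\mathsf h^\vee-2$ pairs with sum $\theta$. Hence
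\begin{equation}\label{eq:coxeter}
\rho_\fk(y)\geq(\mathsf h^\vee-1)\|\ad y\| .
\end{equation}
On the other hand, $2\rho_\fl(y)\leq(\dim L-\rank L)\|\ad y\|$.

(ii) We may take $L$ to be the full block subgroup and $y=i\,\mathrm{diag}(y_1,\dots,y_n)$. Each difference $|y_a-y_b|$ is the measure of the set of real numbers separating $y_a$ from $y_b$. It therefore suffices to treat the case in which the entries take two values. Suppose that these occur $a_i$ and $b_i$ times in the $i$-th block, and put $s=\sum a_i\geq1$ and $t=\sum b_i\geq1$. We must show that $2\sum a_ib_i\leq st-2$, given that $2(a_i+b_i)<s+t$ for all $i$.

If $s=1$, this is the hypothesis for the block with $a_i=1$. If $s\geq2$ and $2b_i<t$ for all $i$, then $2\sum a_ib_i\leq s(t-1)\leq st-2$. In the remaining case, $2b_i\geq t$ for some $i$, and then $s-2a_i>2b_i-t$. We have
\[
2\sum_ja_jb_j\leq2a_ib_i+2(s-a_i)(t-b_i)=st-(s-2a_i)(2b_i-t).
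\]
This suffices if $2b_i>t$. If $2b_i=t$, then $s-a_i$ and $t-b_i$ are positive, so equality in the display would force there to be only two blocks. That is excluded by the hypothesis. The two sides of the inequality are even, so they differ by at least two.

(iii) Take $L=\SO(m)$, and let $y$ have rotation parameters $y_1\geq y_2\geq\cdots\geq0$. Then
\[
\rho_\fk(y)-2\rho_\fl(y)=\sum_i(n-2m+2i)y_i>y_1+y_2=\|\ad y\| .
\]

(iv) Here $\rho_\fk=m\rho_\fl$. By \eqref{eq:coxeter} for $F$, we have $\|\ad y\|\leq\rho_\fl(y)$, with strict inequality if $\rank F\geq2$.

(v) Normalize $y$ so that every simple root takes the value $1$ on it. Then $\rho_\fl(y)=1$, while $\rho_\fk(y)-\|\ad y\|$ is the sum of the heights of the positive roots other than $\theta$. This sum exceeds $2$ outside of types $A_1$ and $A_2$.
\end{proof}

\begin{remark}
Taking $L$ trivial shows that rational bi-invariant metrics on semisimple groups without a direct factor $\Sp(n)$ are spectrally isolated. For these metrics, this confirms a conjecture stated in \cite{GSS}.
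\end{remark}

\begin{remark}\label{rem:limits}
We do not settle the isolation problem for all normal homogeneous spaces. Neither wall-transversality nor \eqref{eq:noSp} can be dropped from Theorem \ref{thm:ray}, as odd functions on $\SO(3)/\SO(2)$ and on $\Sp(1)$ show. The conclusion also fails on the non-symmetric spheres $\SU(n+1)/\SU(n)$, $n\geq2$. There the base point in $\C^{n+1}$ is orthogonal to the kernel of every non-zero $x\in\fp$, so linear functions have zero energy. A proof of isolation for such spaces would have to use more than the ray transform. Rationality is needed in Proposition \ref{prop:positivity} to exclude small denominators, and we do not know whether Theorem \ref{thm:main} holds for irrational normal metrics when $K$ is not simple.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BelkaleKumar} {\sc Belkale, P., and Kumar, S.} Eigenvalue problem and a new product in cohomology of flag varieties. {\em Invent. Math. 166} (2006), 185--228.

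\bibitem{BK} {\sc Benoist, Y., and Kobayashi, T.} Tempered reductive homogeneous spaces. {\em J. Eur. Math. Soc. 17} (2015), 3015--3036.

\bibitem{Besse} {\sc Besse, A. L.} {\em Einstein manifolds}. Springer, Berlin, 1987.

\bibitem{BGO} {\sc Branson, T. P., Gilkey, P. B., and {\O}rsted, B.} Leading terms in the heat invariants. {\em Proc. Amer. Math. Soc. 109} (1990), 437--450.

\bibitem{Dixmier} {\sc Dixmier, J.} Champs de vecteurs adjoints sur les groupes et alg\`ebres de Lie semi-simples. {\em J. Reine Angew. Math. 309} (1979), 183--190.

\bibitem{EG} {\sc Eastwood, M., and Goldschmidt, H.} Zero-energy fields on complex projective space. {\em J. Differential Geom. 94} (2013), 129--157.

\bibitem{Ebin} {\sc Ebin, D. G.} The manifold of Riemannian metrics. {\em Proc. Sympos. Pure Math. 15} (1970), 11--40.

\bibitem{GG} {\sc Gasqui, J., and Goldschmidt, H.} {\em Radon transforms and the rigidity of the Grassmannians}. Ann. of Math. Stud. 156, Princeton University Press, 2004.

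\bibitem{Gilkey} {\sc Gilkey, P. B.} Leading terms in the asymptotics of the heat equation. {\em Contemp. Math. 73} (1988), 79--85.

\bibitem{Gordon} {\sc Gordon, C. S.} Isospectral deformations of metrics on spheres. {\em Invent. Math. 145} (2001), 317--331.

\bibitem{GSS} {\sc Gordon, C. S., Schueth, D., and Sutton, C. J.} Spectral isolation of bi-invariant metrics on compact Lie groups. {\em Ann. Inst. Fourier 60} (2010), 1617--1628.

\bibitem{GS} {\sc Gordon, C. S., and Sutton, C. J.} Spectral isolation of naturally reductive metrics on simple Lie groups. {\em Math. Z. 266} (2010), 979--995.

\bibitem{Guillemin} {\sc Guillemin, V.} Some micro-local aspects of analysis on compact symmetric spaces. In {\em Seminar on micro-local analysis}, Ann. of Math. Stud. 93, Princeton University Press, 1979, 79--111.

\bibitem{GuSt} {\sc Guillemin, V., and Sternberg, S.} Geometric quantization and multiplicities of group representations. {\em Invent. Math. 67} (1982), 515--538.

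\bibitem{Ilmavirta} {\sc Ilmavirta, J.} On Radon transforms on compact Lie groups. {\em Proc. Amer. Math. Soc. 144} (2016), 681--691.

\bibitem{KempfNess} {\sc Kempf, G., and Ness, L.} The length of vectors in representation spaces. {\em Lecture Notes in Math. 732} (1979), 233--243.

\bibitem{KTV} {\sc Klein, S., Thorbergsson, G., and Verh\'oczki, L.} On the Funk transform on compact symmetric spaces. arXiv:0903.4754 (2009).

\bibitem{Knop} {\sc Knop, F.} Weylgruppe und Momentabbildung. {\em Invent. Math. 99} (1990), 1--23.

\bibitem{Kostant} {\sc Kostant, B.} Lie group representations on polynomial rings. {\em Amer. J. Math. 85} (1963), 327--404.

\bibitem{Kuwabara} {\sc Kuwabara, R.} On the characterization of flat metrics by the spectrum. {\em Comment. Math. Helv. 55} (1980), 427--444.

\bibitem{LiuXu} {\sc Liu, K., and Xu, H.} A proof of the spectral rigidity for complex projective space. arXiv:2611.03536 (2026).

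\bibitem{Michel} {\sc Michel, R.} Probl\`emes d'analyse g\'eom\'etrique li\'es \`a la conjecture de Blaschke. {\em Bull. Soc. Math. France 101} (1973), 17--69.

\bibitem{GIT} {\sc Mumford, D., Fogarty, J., and Kirwan, F.} {\em Geometric invariant theory}, third ed. Springer, Berlin, 1994.

\bibitem{Panyushev} {\sc Panyushev, D. I.} On covariants of reductive algebraic groups. {\em Indag. Math. 13} (2002), 125--129.

\bibitem{Schueth} {\sc Schueth, D.} Isospectral metrics on five-dimensional spheres. {\em J. Differential Geom. 58} (2001), 87--111.

\bibitem{Sharafutdinov} {\sc Sharafutdinov, V. A.} Local audibility of a hyperbolic metric. {\em Siberian Math. J. 50} (2009), 929--944.

\bibitem{Tanno} {\sc Tanno, S.} A characterization of the canonical spheres by the spectrum. {\em Math. Z. 175} (1980), 267--274.

\bibitem{Vinberg} {\sc Vinberg, \`E. B.} Complexity of actions of reductive groups. {\em Funct. Anal. Appl. 20} (1986), 1--11.

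\end{thebibliography}

\end{document}
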